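\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{tikz-cd}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\BL}{\mathbb{L}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\sC}{\mathcal{C}}
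\newcommand{\sD}{\mathcal{D}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\mv}{\mathrm{mv}}
\newcommand{\sst}{\mathrm{ss}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SBl}{SBl}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Glue}{Glue}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}

\title{Categorical resolution of derived Artin stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every perfect complex on a bounded derived Artin stack over $\CC$ with a proper good moduli space generates a category that embeds fully faithfully into the derived category of a smooth projective variety. The stack may be singular and need not be a global quotient, and its moduli space need not be projective. For Deligne--Mumford stacks, and in particular for bounded proper derived schemes, the whole category of perfect complexes embeds.

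This extends both the categorical resolution of proper schemes by Kuznetsov and Lunts and the geometricity theorem of Bergh, Lunts and Schn\"urer for smooth Deligne--Mumford stacks. It answers Orlov's geometricity question positively for every smooth and proper category of perfect complexes on such a stack. The proof removes stabilizers, singularities and derived structure by a single sequence of blow-ups, which ends at the empty stack.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection*{Some history}
A \emph{categorical resolution} of a proper dg category is a fully faithful functor to a smooth and proper one. Kuznetsov and Lunts \cite{KL} constructed such a resolution of $\Perf(X)$ for every proper scheme $X$ in characteristic zero. By Orlov's gluing theorem \cite{Orl16}, the target can be taken to be the derived category of a smooth projective variety. In the same paper, Orlov asked whether all smooth and proper dg categories are \emph{geometric}, that is, admissible subcategories of derived categories of smooth projective varieties.

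Stacks and derived schemes are natural places to test this question. Bergh, Lunts and Schn\"urer \cite{BLS} proved that $\Perf(X)$ is geometric when $X$ is a smooth and proper Deligne--Mumford stack. For infinite stabilizers, \v{S}penko and Van den Bergh \cite{SVdB23} embedded their noncommutative crepant resolutions of reductive quotients of smooth varieties into the derived category of Kirwan's partial desingularization. On the derived side, embeddings into smooth projective varieties were found for finite-dimensional dg algebras by Orlov \cite{Orl20} and for proper connective dg algebras by Raedschelders and Stevenson \cite{RS}. The latter result covers derived schemes of dimension zero. De Deyn \cite{DD} gave another proof of the theorem of \cite{KL} and announced an extension to orders.

None of this is a formal consequence of properness, since Efimov \cite{Efi} found a proper dg algebra with no categorical resolution. The problem treated here is whether such an algebra can be the endomorphism algebra of a perfect complex on a derived Artin stack with a proper good moduli space. We show that it cannot. We are not aware of an earlier solution even for singular proper Deligne--Mumford stacks, or for proper derived schemes of positive dimension.

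\subsection*{Categorical resolution: statement of results}
We call a derived Artin stack $X$ \emph{bounded} if its classical truncation $X_\cl$ is of finite type over $\CC$ with affine diagonal, and the sheaves $\pi_i\sO_X$ are coherent and vanish for $i\gg0$. For example, quasi-compact quasi-smooth stacks with affine diagonal are bounded. We write $\langle E\rangle$ for the thick subcategory generated by an object $E$.

\begin{theorem*}[Theorem~\ref{thm:main}]
Let $X$ be a bounded derived Artin stack such that $X_\cl$ has a proper good moduli space.
\begin{enumerate}
\item For every $E\in\Perf(X)$ there are a smooth projective variety $Y$ and a fully faithful functor $\langle E\rangle\to\Perf(Y)$.
\item If $X$ has finite stabilizers, then there are a smooth projective variety $Y$ and a fully faithful functor $\Perf(X)\to\Perf(Y)$.
\end{enumerate}
\end{theorem*}

The restriction to $\langle E\rangle$ in (i) is necessary. Indeed, $\Perf(B\Gm)$ contains infinitely many mutually orthogonal exceptional objects.

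The geometric input is a refinement of the stabilizer reduction of Kirwan \cite{Kir} and Edidin--Rydh \cite{ER} in which all centers are smooth. For a closed substack $C$ with ideal $I$, we call the semistable locus of $\Proj\Sym(I)$ the \emph{saturated symmetric blow-up} along $C$.

\begin{theorem*}[Theorem~\ref{thm:sequence}]
Let $X$ be a classical stack of finite type, with affine diagonal and a proper good moduli space. There is a sequence of saturated symmetric blow-ups
\[
\emptyset=X_r\longrightarrow\dots\longrightarrow X_1\longrightarrow X_0=X
\]
in which every center $C_i\subseteq X_i$ is smooth and has stabilizers of constant dimension.
\end{theorem*}

Each $\Perf(C_i)$ is a direct sum of geometric categories, which we call its \emph{blocks}. Our resolution of $\langle E\rangle$ has a semiorthogonal decomposition into finitely many such blocks, with repetitions. The centers depend only on $X_\cl$. The derived structure and the object $E$ affect only which blocks occur, how often, and how they are glued.

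The passage from $X_{i+1}$ to $X_i$ adapts the construction of \cite{KL}, where a blow-up is glued to an Auslander category on a thickening of its center. Our blow-ups are not proper, because unstable points have been removed. The key observation is that, for a fixed $E$, these points contribute no cohomology once the thickening is deep enough.

\subsection*{Geometricity, twisted sheaves and group actions}
It follows that derived Artin stacks with proper good moduli spaces give no new smooth and proper categories of perfect complexes.

\begin{theorem*}[Corollary~\ref{cor:orlov}]
Let $X$ be a bounded derived Artin stack such that $X_\cl$ has a proper good moduli space. Every smooth and proper category that embeds fully faithfully into $\Perf(X)$ is geometric.
\end{theorem*}

The proof does not require vector bundles on $X$. It therefore also resolves the category of $\alpha$-twisted perfect complexes on a proper scheme when $\alpha$ is not torsion (Corollary~\ref{cor:twisted}). Finally, part (i) of the main theorem extends to quotients of the stacks above by connected reductive groups, although these usually have no good moduli space (Theorem~\ref{thm:equivariant}).

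\subsection*{Future directions}
We make no claim about Orlov's question for abstract dg categories. We also do not know whether part (i) of the main theorem holds for every stack with affine stabilizers on which all coherent sheaves have finite-dimensional cohomology.

\subsection*{Layout of the paper}
The results that we quote are collected in \S\ref{sec:background}. Blocks are introduced in \S\ref{sec:blocks}, and the classical sequence of blow-ups is built in \S\ref{sec:blowups}. In \S\ref{sec:derived} we equip these blow-ups with bounded derived structures, and in \S\ref{sec:auslander} we study Auslander categories. The main theorem is proved in \S\ref{sec:resolution} and applied in \S\ref{sec:applications}.

\subsection*{Notation and conventions}
The ground field is $\CC$, and indexing is homological. Categories are stable, idempotent complete and $\CC$-linear $\infty$-categories, and functors between them are exact and $\CC$-linear. The symbols $\Hom$ and $\Gamma$ denote complexes. Pullbacks and tensor products of complexes are derived, whereas $\Sym$ is the classical symmetric algebra. Given a map $Q'\to Q$ of complexes, we write $Q/Q'$ for its cofiber. In a semiorthogonal decomposition $\langle\sC_1,\dots,\sC_n\rangle$ we have $\Hom(\sC_j,\sC_i)=0$ for $j>i$. A complex is \emph{bounded coherent} if the sum of its homotopy sheaves is coherent. The identity component of a group $G$ is $G^0$.

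\section{Recollections on categories and stacks}\label{sec:background}

\subsection{Geometric categories}
A small category is \emph{proper} if its $\Hom$ complexes have finite-dimensional total homology. It is \emph{smooth and proper} if it is the category of perfect modules over a smooth and proper dg algebra. It is \emph{geometric} if it is equivalent to an admissible subcategory of $\Perf(Y)$ for a smooth projective variety $Y$. Geometric categories are smooth and proper. In particular, each is generated by one object.

\begin{theorem}\label{thm:quoted}\mbox{}
\begin{enumerate}
\item \cite[Theorem~4.15]{Orl16} A proper category with a finite semiorthogonal decomposition into geometric categories is geometric.
\item \cite[\S6]{BLS} If $T$ is a smooth and proper Deligne--Mumford stack, then $\Perf(T)$ is geometric.
\end{enumerate}
\end{theorem}

For a functor $v\colon\sA\to\sD$, let $\Glue(v)$ be the category of triples $(N,A,\nu)$ with $N\in\sD$, $A\in\sA$ and $\nu\colon N\to vA$. The complex of maps from $(N,A,\nu)$ to $(N',A',\nu')$ is
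\begin{equation}\label{eq:glue}
\Hom(N,N')\times_{\Hom(N,vA')}\Hom(A,A').
\end{equation}
The objects $(N,0,0)$ and $(0,A,0)$ give a semiorthogonal decomposition $\Glue(v)=\langle\sD,\sA\rangle$. By \eqref{eq:glue}, this category is proper if $\sD$ and $\sA$ are.

\subsection{Good moduli spaces}\label{sub:gms}
We say that a derived stack $X$ \emph{satisfies $(\star)$} if it is bounded and there is a good moduli space $p\colon X_\cl\to M$ with $M$ proper over $\CC$. We use the following facts about a classical stack $X$ satisfying $(\star)$.

\begin{enumerate}
\item The functor $p_*$ on quasi-coherent sheaves is exact and preserves coherence. If $S$ is an $\sO_X$-algebra of finite type, then $p_*S$ is of finite type and $\Spec_XS\to\Spec_Mp_*S$ is a good moduli space \cite[\S4]{Alp}. In particular, closed substacks of $X$ satisfy $(\star)$.

\item A \emph{slice} is an \'etale map $\Spec B^G\to M$ over which $X$ becomes isomorphic to $[\Spec B/G]$, with $G$ reductive. The space $M$ is covered by slices in which $G$ is the stabilizer of a closed point of $X$ \cite[Theorem~4.12]{AHR}.

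\item Let $S=\bigoplus_{i\ge0}S_i$ be a graded algebra of finite type with $S_0=\sO_X$. The \emph{saturated} projective spectrum is the open substack of $\Proj_XS$ on which some local section of some $p_*S_i$, $i>0$, is nonzero. Its good moduli space is $\Proj_Mp_*S$ \cite[\S3.1]{ER}. Hence it satisfies $(\star)$.

\item Suppose that all stabilizers of $X$ have dimension at most $d$. The points with $d$-dimensional stabilizer form a closed substack $X^d$, whose pullback to any slice with $\dim G=d$ is $[(\Spec B)^{G^0}/G]$. Here $(\Spec B)^{G^0}$ is the scheme-theoretic fixed locus. See \cite[Appendix~C]{ER} and \cite[\S4]{HRS}.
\end{enumerate}

Now let $X$ be a derived stack satisfying $(\star)$. The heart of $\QCoh(X)$ is the category of quasi-coherent sheaves on $X_\cl$. By (i), the complex $\Gamma(X,N)$ therefore has finite-dimensional total homology whenever $N$ is bounded coherent. In particular, $\Perf(X)$ is proper.

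\section{Smooth stacks with stabilizers of constant dimension}\label{sec:blocks}

In this short section we describe the categories out of which the resolution is assembled.

\begin{proposition}\label{prop:blocks}
Let $C$ be a smooth stack satisfying $(\star)$ whose stabilizers all have the same dimension. Then $\Perf(C)$ is an orthogonal direct sum of full subcategories, each equivalent to a direct factor of the category of perfect complexes on a smooth and proper Deligne--Mumford stack. In particular, each summand is geometric.
\end{proposition}

We call the summands constructed in the proof the \emph{blocks} of $C$. Every perfect complex lies in a finite sum of blocks.

\begin{proof}
Consider a slice $[\Spec B/G]$ in which $G$ is a stabilizer. Every point of $\Spec B$ is fixed by $G^0$, and $B$ is reduced, so $G^0$ acts trivially. The identity components of the stabilizers therefore form a smooth, open and closed normal subgroup of the inertia stack of $C$. Let $C\to T$ be the rigidification along this subgroup \cite[Theorem~A.1]{AOV}. Over the slice, $T$ is $[\Spec B/(G/G^0)]$. Thus $T$ is a smooth Deligne--Mumford stack, proper over the good moduli space of $C$, and hence proper. Moreover, $T$ is covered by \'etale maps $U\to T$ with $C\times_TU\simeq U\times BG^0$.

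Let $\sG$ be the stack over $T$ whose $U$-points are the vector bundles on $C\times_TU$ that are irreducible representations on all geometric fibers. \'Etale locally on $T$, it is the disjoint union of copies of $U\times B\Gm$ indexed by the irreducible representations of $G^0$. So $\sG$ is a $\Gm$-gerbe over a stack $\widetilde T$, and $\widetilde T\to T$ is a locally constant \'etale cover, possibly of infinite degree.

Let $T'$ be a connected component of $\widetilde T$. We claim that it is finite over $T$. It is again a locally constant cover, and it is irreducible because it is smooth. Its geometric generic fiber over $T$ maps to its generic point, and hence lies in any nonempty quasi-compact open substack of $T'$. This fiber is therefore finite, which proves the claim.

Let $\sG'\to T'$ be the restriction of $\sG$, and let $\Perf(\sG')_{-1}$ consist of the perfect complexes of weight $-1$. The universal bundle on $C\times_T\sG'$ has weight $1$. Its tensor product with an object of $\Perf(\sG')_{-1}$ thus descends to $C\times_TT'$, and can be pushed forward along the finite \'etale map to $C$. We obtain a functor
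\[
\bigoplus\nolimits_{T'}\Perf(\sG')_{-1}\longrightarrow\Perf(C).
\]
\'Etale locally on $T$, this is the isotypic decomposition for $G^0$. Since $T$ is quasi-compact, a perfect complex involves only finitely many components $T'$. So the functor is an equivalence.

It remains to describe $\Perf(\sG')_{-1}$. Push forward a line bundle of weight $-1$ from an \'etale chart on which $\sG'$ is trivial. A sufficiently large coherent subsheaf of the result has generic rank $n>0$. This subsheaf is perfect, because $\sG'$ is smooth, and its determinant has weight $-n$. The $\Gm$-torsor $T''\to\sG'$ associated with the determinant is a $\mu_n$-gerbe over $T'$, and so is a smooth and proper Deligne--Mumford stack. Pullback identifies $\Perf(\sG')_{-1}$ with the direct factor of $\Perf(T'')$ of weight $-1$ modulo $n$, as one checks \'etale locally on $T'$. This factor is geometric by Theorem~\ref{thm:quoted}(ii).
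\end{proof}

\section{Stabilizer reduction with smooth centers}\label{sec:blowups}

All stacks in this section are classical and of finite type, with affine diagonal.

\subsection{Symmetric blow-ups}
For a closed substack $C\subseteq Z$ with ideal $I$, the \emph{symmetric blow-up} is
\[
\SBl_CZ\coloneqq\Proj_Z\Sym(I).
\]
It commutes with flat base change. Let $C\subseteq Z\subseteq W$ be closed substacks, with ideals $I_Z\subseteq I_C\subseteq\sO_W$. Then $\SBl_CZ$ is the closed substack of $\SBl_CW$ cut out by the sections of $\sO(1)$ coming from $I_Z\subseteq I_C$.

If $W$ and $C$ are smooth, then $\SBl_CW$ is the usual blow-up $W'$, with exceptional divisor $D$. In this case the ideal of $\SBl_CZ$ is
\begin{equation}\label{eq:controlled}
I_Z\cdot\sO_{W'}(D).
\end{equation}
This is the transform of the marked ideal $(I_Z,1)$ used in resolution of singularities.

\begin{proposition}\label{prop:order}
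For every stack $Z$ there are a finite sequence $Z_0=Z,Z_1,\dots,Z_s=\emptyset$ and smooth closed substacks $C_i\subseteq Z_i$ with $Z_{i+1}=\SBl_{C_i}Z_i$.
\end{proposition}

\begin{proof}
We use order reduction for marked ideals, with mark $1$ and empty initial boundary; see \cite[Theorem~3.69 and (3.71)]{Kol} and \cite{Wlo}. It assigns to a nowhere dense closed subscheme $Z$ of a smooth scheme $W$ a sequence of blow-ups of $W$. The centers are smooth and lie in the successive transforms \eqref{eq:controlled} of $Z$, and the last transform is empty. The assignment commutes with smooth morphisms, up to omitting empty blow-ups, and with closed embeddings of $W$ into larger smooth schemes.

For affine $Z$, choose a nowhere dense closed embedding into an affine space $W$. By \eqref{eq:controlled}, the transforms of $Z$ form a sequence of the required kind. Given a second such embedding $Z\subseteq W_1$, extend $Z\to W_1$ to a map $W\to W_1$. Its graph is a closed embedding $W\to W\times W_1$ that restricts to the diagonal embedding of $Z$. The same holds with $W$ and $W_1$ exchanged. Hence the sequence $(Z_i,C_i)$ is independent of the embedding.

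A smooth morphism $Z'\to Z$ is, Zariski locally on $Z'$, the base change of a smooth morphism to $W$. The sequence therefore commutes with smooth surjections of affine schemes. For a stack $Z$, choose a smooth affine cover $U\to Z$. The two pullbacks of the sequence of $U$ to the affine scheme $U\times_ZU$ agree, so the centers descend one after the other.
\end{proof}

\subsection{The locus of maximal stabilizer dimension}
Let $X$ satisfy $(\star)$ and let $C\subseteq X$ be closed, with ideal $I$. The \emph{saturated symmetric blow-up} of $X$ along $C$ is the saturated projective spectrum $X'\subseteq\SBl_CX$ of $\Sym(I)$. It satisfies $(\star)$. It is representable over $X$, so the maximal dimension of a stabilizer does not increase.

\begin{lemma}\label{lem:max}
Suppose that the stabilizers of $X$ have dimension at most $d$, and that $C\subseteq X^d$. Then $\SBl_C(X^d)$ is contained in $X'$, and
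\[
(X')^d=\SBl_C(X^d)
\]
as closed substacks. In particular, $X'=\SBl_CX$ if $d=0$.
\end{lemma}

\begin{proof}
Both sides are empty over a slice with $\dim G<d$. So we may assume that $X=[\Spec B/G]$ with $\dim G=d$. Put $H=G^0$ and write $B=B^H\oplus B^\mv$, where $B^\mv$ is the sum of the nontrivial isotypic components for $H$. The ideal of $X^d$ is generated by $B^\mv$, so $I=I^H\oplus B^\mv$.

Let $P=\Proj\Sym_B(I)$. Then $X'=[P^\sst/G]$, where $P^\sst$ is the locus on which some $G$-invariant element of positive degree is nonzero. We may use $H$-invariants instead, since they are integral over the $G$-invariants. By \S\ref{sub:gms}(iv), we have $(X')^d=[(P^\sst)^H/G]$. On the other hand, $\SBl_C(X^d)=[Z/G]$, where $Z\subseteq P$ is cut out by the sections of $\sO(1)$ coming from $B^\mv\subseteq I$.

Let $P^\circ\subseteq P^\sst$ be the union of the charts $D_+(h)$ for $h\in I^H$. As $I$ generates $\sO(1)$, we have $Z\subseteq P^\circ$. Now let $y$ be a closed point of $(P^\sst)^H$. The group $H$ acts on $\sO(1)|_y$ by a character. A positive power of this character is trivial by semistability, so the character is trivial because $H$ is connected. The equivariant surjection $I\to\sO(1)|_y$ is then nonzero on $I^H$. Thus $(P^\sst)^H\subseteq P^\circ$ as well.

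It remains to compare the two subschemes on a chart $D_+(h)$ with $h\in I^H$. For $b\in B^\mv$ we have $b=h\cdot(b/h)$. The coordinate ring of the chart is therefore generated by the invariant elements in $B^H$ and $I^H/h$, together with $B^\mv/h$. So the ideal of the fixed locus is generated by $B^\mv/h$, and this is the ideal of $Z$.
\end{proof}

\begin{theorem}\label{thm:sequence}
Let $X$ be a classical stack satisfying $(\star)$. There is a sequence $X_0=X,X_1,\dots,X_r=\emptyset$ of stacks satisfying $(\star)$, in which $X_{i+1}$ is the saturated symmetric blow-up of $X_i$ along a smooth closed substack $C_i$ with stabilizers of constant dimension.
\end{theorem}

\begin{proof}
Let $d$ be the maximal dimension of a stabilizer, and apply Proposition~\ref{prop:order} to $Z=X^d$. By Lemma~\ref{lem:max} and induction, we can use the same centers to blow up $X$, and then $(X_i)^d=Z_i$ for all $i$. The stabilizers of each $C_i$ have dimension $d$. Since $Z_s$ is empty, those of $X_s$ have dimension less than $d$. We now repeat the argument. After the round with $d=0$, the stack is empty.
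\end{proof}

\section{Bounded derived enhancements of blow-ups}\label{sec:derived}

Let $X$ be a derived stack satisfying $(\star)$, and let $C\subseteq X_\cl$ be a classical closed substack with ideal $I\subseteq\pi_0\sO_X$. We lift the saturated symmetric blow-up of $X_\cl$ to a bounded derived stack over $X$.

\subsection{A bounded Rees algebra}
Let $t$ be a variable of degree $-1$, and put $\Theta=[\Spec\CC[t]/\Gm]$. Objects of $\QCoh(X\times\Theta)$ are graded $\sO_X[t]$-modules $\bigoplus_iQ_i$. Equivalently, they are filtered objects $\cdots\to Q_{i+1}\to Q_i\to\cdots$ of $\QCoh(X)$, with the tensor product given by Day convolution \cite{Mou}.

For a local section $x$ of $I$, write $[x]$ for the corresponding element of $\Sym^1(I)$. Consider the discrete graded algebra
\[
R^{(0)}=\Sym(I)[t]\big/\bigl(t[x]-x : x\in I\bigr).
\]
Its component of degree $i$ is $\Sym^i(I)$ for $i\ge0$, and $\pi_0\sO_X$ for $i\le0$. Indeed, these modules clearly surject onto the components. Inverse maps are obtained by letting $t$ act through
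\[
[x_0][x_1]\cdots[x_i]\longmapsto x_0\cdot[x_1]\cdots[x_i],
\]
which is well defined since $x[y]=y[x]$. Note that $R^{(0)}[t^{-1}]=\pi_0\sO_X[t^{\pm1}]$.

\begin{proposition}\label{prop:rees}
There is a connective commutative algebra $R=\bigoplus_{i\in\ZZ}F^i$ in $\QCoh(X\times\Theta)$ with the following properties.
\begin{enumerate}
\item We have $\pi_0R=R^{(0)}$, and $\bigoplus_n\pi_nR$ is a finitely generated $R^{(0)}$-module.
\item The unit gives $F^i\simeq\sO_X$ for $i\le0$, and $F^0/F^1\simeq\sO_C$.
\end{enumerate}
\end{proposition}

\begin{proof}
We construct the truncations $R^{(n)}=\tau_{\le n}R$ by induction, together with equivalences $R^{(n)}[t^{-1}]\simeq(\tau_{\le n}\sO_X)[t^{\pm1}]$ of graded $\sO_X[t^{\pm1}]$-algebras. Suppose that $n\ge1$ and that $R^{(n-1)}$ is given, with finitely generated homotopy. Put $N=\pi_n\sO_X$.

By \cite[Corollary~7.4.1.28]{HA}, the $\sO_X$-algebra $\tau_{\le n}\sO_X$ is a square-zero extension of $\tau_{\le n-1}\sO_X$, classified by a derivation with values in $N[n+1]$. Extending $t$-linearly and restricting to $R^{(n-1)}$ gives a map of graded modules
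\[
\eta\colon\BL\longrightarrow N[t^{\pm1}][n+1],\qquad \BL=\BL_{R^{(n-1)}/\sO_X[t]}.
\]
The algebra $R^{(n-1)}$ is almost of finite presentation over $\sO_X[t]$, so $\BL$ is connective and almost perfect \cite[Proposition~7.2.4.31, Theorem~7.4.3.18]{HA}. Mapping spaces out of $\BL$ thus commute with filtered colimits of $(n+1)$-truncated modules on affine charts. They also do so globally: these spaces are uniformly truncated, so descent computes them by a finite limit.

The module $N[t^{\pm1}]$ is a quasi-coherent sheaf on the noetherian stack $[\Spec R^{(0)}/\Gm]$, and is therefore the union of its finitely generated graded submodules. It follows that $\eta$ factors through $N'[n+1]$ for one such submodule $N'$. We enlarge $N'$ so that it contains the component of degree $1$, and hence all components of degree at most $1$. Define $R^{(n)}$ to be the resulting square-zero extension of $R^{(n-1)}$ by $N'[n]$. Inverting $t$ recovers $(\tau_{\le n}\sO_X)[t^{\pm1}]$.

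Since $X$ is bounded, we can stop once $\tau_{\le n}\sO_X=\sO_X$. Property (i) holds by construction. The map $F^i\to R[t^{-1}]_i=\sO_X$ is an equivalence for $i\le0$, and is inverse to the unit. For $i=1$, it is an isomorphism on $\pi_n$ for $n>0$, and the inclusion of $I$ on $\pi_0$. This proves (ii).
\end{proof}

Fix such an $R$ and put $W=[\Spec_XR/\Gm]$. The open substack of $W_\cl$ on which the elements of degree $1$ do not all vanish is $\SBl_CX_\cl$.

\begin{definition}\label{def:enhancement}
Let $X'\subseteq W$ be the open substack whose classical truncation is the saturated symmetric blow-up of $X_\cl$ along $C$. We call $f\colon X'\to X$ a \emph{bounded blow-up} of $X$ along $C$.
\end{definition}

By Proposition~\ref{prop:rees}(i) and \S\ref{sub:gms}(iii), the stack $X'$ satisfies $(\star)$. The tautological line bundles $\sO_W(i)$, with the maps $t\colon\sO_W(i+1)\to\sO_W(i)$, form a filtered algebra on $W$ whose pushforward to $X$ is $R$. By adjunction and restriction we obtain a map of filtered algebras
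\begin{equation}\label{eq:filtered}
f^*F^\bullet\longrightarrow\sO_{X'}(\bullet).
\end{equation}

\subsection{Cohomology in high degree}
Although $f$ need not be proper, a form of Serre's theorem holds after taking global sections.

\begin{proposition}\label{prop:serre}
Let $K\in\Perf(X)$. For all sufficiently large $m$, the map
\[
\Gamma(X,K\otimes F^m)\longrightarrow\Gamma(X',f^*K\otimes\sO_{X'}(m))
\]
is an equivalence. If $X$ has finite stabilizers, the bound on $m$ can be chosen independently of $K$.
\end{proposition}

\begin{proof}
The map is restriction from $W$ to $X'$, applied to the $m$-th twist of the bounded coherent complex $K|_W$. By passing to homotopy sheaves, it suffices to treat a coherent sheaf on $W_\cl$, that is, a finitely generated graded $R^{(0)}$-module $N$. Put $S=\Sym(I)$. For large $i$ we have $N_{i+1}=S_1N_i$, so $N_{\ge0}$ is finitely generated over $S$. By \S\ref{sub:gms}(i), the algebra $p_*S$ is of finite type and $p_*N_{\ge0}$ is a finitely generated module over it.

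We compare the derived pushforwards to $M$. As $M$ is quasi-compact, we may replace it with an affine \'etale cover. Let $h_1,\dots,h_l$ be homogeneous generators of the irrelevant ideal $(p_*S)_+$. The loci $\{h_j\ne0\}$ in $W_\cl$ cover $X'_\cl$. They and their intersections are affine over $W_\cl$, and so have no higher quasi-coherent cohomology. The sections of $N(m)$ on $\{h\neq0\}$ are $(p_*N)[h^{-1}]_m$.

For $m\ge0$, the fiber of the restriction map is therefore the degree $m$ part of the extended \v{C}ech complex of $p_*N_{\ge0}$ with respect to $h_1,\dots,h_l$. This complex computes local cohomology along $(p_*S)_+$. For a finitely generated graded module, that local cohomology vanishes in all sufficiently large degrees.

If the stabilizers are finite, then $X'_\cl=\Proj S$ by Lemma~\ref{lem:max}. The same argument on a smooth affine cover of $X$ shows that $F^m\to f_*\sO_{X'}(m)$ is an equivalence for $m\gg0$. The last assertion follows from the projection formula.
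\end{proof}

\section{Auslander categories}\label{sec:auslander}

We keep the notation of \S\ref{sec:derived} and fix an integer $m\ge1$. The category below is a derived version of the Auslander construction in \cite{KL}. Its description by filtered modules follows \cite{KK,DD}.

\subsection{Modules with a finite filtration}
Let $\Fil(X)$ be the category of diagrams $\cdots\to A^1\to A^0$ in $\QCoh(X)$, with Day convolution. The associated graded functor, with components $\gr^aA=A^a/A^{a+1}$, is symmetric monoidal. We regard $F=(F^i)_{i\ge0}$ as a commutative algebra in $\Fil(X)$.

The inclusion of the diagrams with $A^i=0$ for $i\ge m$ has a left adjoint $\lambda$, given by
\[
(\lambda A)^i=A^i/A^m\qquad(0\le i\le m).
\]
Its kernel consists of the diagrams with $\gr^aA=0$ for all $a<m$. This is a tensor ideal, so $\lambda$ lifts to $F$-modules. Let $\sB$ be the category of $F$-modules $A$ with $A^i=0$ for $i\ge m$. Limits and colimits in $\sB$ are computed termwise.

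For $0\le a\le m$, let $F\{a\}$ be the free $F$-module on a generator in filtration $a$, so that $F\{a\}^i=F^{\max(i-a,0)}$. Put $P_a=\lambda(F\{a\})$. Then $P_m=0$, and
\begin{equation}\label{eq:free}
\Hom_\sB(Q\otimes P_a,A)\simeq\Hom_X(Q,A^a)
\end{equation}
for $Q\in\QCoh(X)$ and $A\in\sB$. For $b<m$, the complex $\gr^bP_a$ is $\gr^{b-a}F$ if $b\ge a$, and is zero otherwise.

Since $\gr^0F=\sO_C$, we have functors
\[
\gr^a\colon\sB\longrightarrow\QCoh(C)\qquad(0\le a<m).
\]
They preserve limits and colimits. Let $L_a$ be the left adjoint of $\gr^a$. The transformation $A^{a+1}\to A^a$ corresponds under \eqref{eq:free} to a map $P_a\to P_{a+1}$. Comparing corepresented functors gives
\begin{equation}\label{eq:standard}
L_a(Q|_C)\simeq Q\otimes\fib(P_a\to P_{a+1})\qquad\text{for }Q\in\QCoh(X).
\end{equation}

\begin{lemma}\label{lem:local}
Let $N\in\Perf(C)$, and let $u\colon U\to X$ be smooth with $U$ affine. Then $u^*L_aN$ lies in the thick subcategory generated by $u^*P_a$ and $u^*P_{a+1}$.
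\end{lemma}

\begin{proof}
The same definitions make sense over $U$. The functor $\gr^a$ commutes with $u_*$, so $L_a$ commutes with $u^*$. Since $C\times_XU$ is affine, its perfect complexes are generated by its structure sheaf. Now apply \eqref{eq:standard} with $Q=\sO$.
\end{proof}

\begin{proposition}\label{prop:auslander}
Let $\sS\subseteq\Perf(C)$ be a thick subcategory, and let $\sA(\sS)\subseteq\sB$ be the thick subcategory generated by $L_0\sS,\dots,L_{m-1}\sS$.
\begin{enumerate}
\item The functors $L_a$ are fully faithful, and
\[
\sA(\sS)=\langle L_{m-1}\sS,\dots,L_1\sS,L_0\sS\rangle.
\]
\item The category $\sA(\sS)$ is proper.
\item If $E\in\Perf(X)$ and $E|_C\in\sS$, then $E\otimes P_0\in\sA(\sS)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) We show that the unit $N\to\gr^aL_aN$ is an equivalence and that $\gr^bL_aN=0$ for $b<a$. The map $C\to X$ is affine, so the objects $Q|_C$ generate $\QCoh(C)$ under colimits. We may thus take $N=Q|_C$. For $b\le a$ we have $\gr^bP_{a+1}=0$, so \eqref{eq:standard} gives $\gr^bL_aN\simeq Q\otimes\gr^bP_a$. This vanishes if $b<a$. If $b=a$, it is $Q|_C$. The unit is then the $\sO_C$-linear map induced by the class of the generator of $P_a$, and so is the identity. Finally, the stable subcategory generated by a semiorthogonal sequence of idempotent complete subcategories is already thick.

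(ii) We have $\Hom(L_bN,L_aN')=\Hom_C(N,\gr^bL_aN')$. Each $F^i$ is bounded coherent, so Lemma~\ref{lem:local} shows that $\gr^bL_aN'$ is bounded coherent when $N'$ is perfect. The claim follows because $C$ satisfies $(\star)$.

(iii) By \eqref{eq:standard} and $P_m=0$, the object $E\otimes P_0$ is an iterated extension of the objects $L_a(E|_C)$.
\end{proof}

\subsection{The functor to the blow-up}
Let $F'$ be the algebra $(\sO_{X'}(i))_{i\ge0}$ in $\Fil(X')$. Using \eqref{eq:filtered}, define
\[
w\colon\sB\longrightarrow\QCoh(X'),\qquad w(A)=\bigl(\lambda(F'\otimes_{f^*F}f^*A)\bigr)^0.
\]
There is a natural map
\begin{equation}\label{eq:kappa}
\kappa_A\colon f^*(A^0)\longrightarrow w(A).
\end{equation}
Base change preserves the kernel of $\lambda$, and sends $F\{a\}$ to $F'\{a\}$. Hence
\begin{equation}\label{eq:w}
w(Q\otimes P_a)\simeq f^*Q\otimes\bigl(\sO_{X'}/\sO_{X'}(m-a)\bigr).
\end{equation}
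Under this equivalence, $\kappa_{Q\otimes P_a}$ is the map induced by \eqref{eq:filtered}.

\begin{lemma}\label{lem:perfect}
The functor $w$ sends $\sA(\Perf(C))$ to $\Perf(X')$.
\end{lemma}

\begin{proof}
The complexes $w(P_a)$ are cofibers of maps of line bundles, by \eqref{eq:w}. The functor $w$ commutes with smooth base change on $X$, and being perfect is a local property. So the claim follows from Lemma~\ref{lem:local}.
\end{proof}

\section{Categorical resolution of Artin stacks}\label{sec:resolution}

\subsection{The effect of one blow-up}

\begin{proposition}\label{prop:step}
Let $X$ satisfy $(\star)$, and let $C\subseteq X_\cl$ be a smooth closed substack with stabilizers of constant dimension. Let $f\colon X'\to X$ be a bounded blow-up along $C$.

For every $E\in\Perf(X)$ there are an integer $m$, a finite sum $\sS$ of blocks of $C$, and an object $E'\in\Perf(X')$ with the following property. If $\langle E'\rangle$ embeds fully faithfully into a proper category $\sD'$, then $\langle E\rangle$ embeds fully faithfully into a proper category with a semiorthogonal decomposition
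\[
\sD=\langle\sD',\underbrace{\sS,\dots,\sS}_{m}\rangle.
\]

If $X$ has finite stabilizers, the same holds with $\langle E\rangle$, $\langle E'\rangle$ and $\sS$ replaced by $\Perf(X)$, $\Perf(X')$ and $\Perf(C)$.
\end{proposition}

\begin{proof}
Choose $m\ge1$ so that Proposition~\ref{prop:serre} holds for $K=E^\vee\otimes E$. By Proposition~\ref{prop:blocks}, there is a finite sum $\sS$ of blocks containing $E|_C$. It is generated by one object $N$. Put
\[
E'=f^*E\oplus\bigoplus_{a=0}^{m-1}w(L_aN).
\]
This is perfect by Lemma~\ref{lem:perfect}. The category $\langle E'\rangle$ contains both $f^*\langle E\rangle$ and $w(\sA(\sS))$.

Let $\theta\colon\langle E'\rangle\to\sD'$ be fully faithful, and define
\[
\sD=\Glue\bigl(\theta w\colon\sA(\sS)\to\sD'\bigr).
\]
By Proposition~\ref{prop:auslander}, this category is proper and has the stated decomposition. For $Q\in\langle E\rangle$, let $\nu_Q$ be the composite
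\[
f^*Q\longrightarrow f^*\bigl((Q\otimes P_0)^0\bigr)\xrightarrow{\ \kappa\ }w(Q\otimes P_0),
\]
where the first map comes from the unit of the adjunction \eqref{eq:free}. By Proposition~\ref{prop:auslander}(iii), we obtain a functor
\[
\Phi\colon\langle E\rangle\longrightarrow\sD,\qquad\Phi(Q)=\bigl(\theta f^*Q,\ Q\otimes P_0,\ \theta\nu_Q\bigr).
\]

It suffices to show that $\Phi$ is an equivalence on $\Hom(E,E)$. Since $\theta$ is fully faithful, \eqref{eq:glue} identifies $\Hom(\Phi E,\Phi E)$ with
\[
\Hom(f^*E,f^*E)\times_{\Hom(f^*E,\,w(E\otimes P_0))}\Hom_\sB(E\otimes P_0,E\otimes P_0).
\]
For any $A\in\sB$, applying $w$ and composing with $\nu_E$ gives a map
\[
\Hom_X(E,A^0)\simeq\Hom_\sB(E\otimes P_0,A)\longrightarrow\Hom(f^*E,wA).
\]
By naturality of \eqref{eq:kappa}, it is the map induced by $\kappa_A$. In view of \eqref{eq:w}, we must therefore show that the square
\[
\begin{tikzcd}
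\Gamma(X,K)\arrow[r]\arrow[d]&\Gamma(X,K\otimes F^0/F^m)\arrow[d]\\
\Gamma(X',f^*K)\arrow[r]&\Gamma\bigl(X',f^*K\otimes\sO_{X'}/\sO_{X'}(m)\bigr)
\end{tikzcd}
\]
induced by \eqref{eq:filtered} is Cartesian. The map between the horizontal fibers is
\[
\Gamma(X,K\otimes F^m)\longrightarrow\Gamma(X',f^*K\otimes\sO_{X'}(m)),
\]
which is an equivalence by the choice of $m$.

If the stabilizers are finite, choose $m$ so that Proposition~\ref{prop:serre} holds for all $K$, and take $\sS=\Perf(C)$. Then $\Phi$ is defined on $\Perf(X)$. The same computation with $K=Q_1^\vee\otimes Q_2$ shows that it is an equivalence on every $\Hom(Q_1,Q_2)$.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
Let $X$ be a bounded derived Artin stack such that $X_\cl$ has a proper good moduli space. Let $C_0,\dots,C_{r-1}$ be the centers of a sequence for $X_\cl$ as in Theorem~\ref{thm:sequence}. Let $\sC$ be one of the following categories:
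\begin{enumerate}
\item $\langle E\rangle$, for any $E\in\Perf(X)$;
\item $\Perf(X)$, if $X$ has finite stabilizers.
\end{enumerate}
Then $\sC$ embeds fully faithfully into a geometric category $\sD$ that has a finite semiorthogonal decomposition into blocks of the $C_i$. In particular, $\sC$ embeds fully faithfully into $\Perf(Y)$ for a smooth projective variety $Y$.
\end{theorem}

\begin{proof}
We first construct an embedding into a proper category with such a decomposition, by induction on $r$. If $r=0$, then $X$ is empty and we take $\sD=0$. Otherwise, let $X'$ be a bounded blow-up of $X$ along $C_0$. It satisfies $(\star)$, and its classical truncation has a sequence with centers $C_1,\dots,C_{r-1}$. The induction hypothesis for $X'$ and Proposition~\ref{prop:step} give the embedding for $X$. In case (ii), note that $\Perf(C_0)$ has one block for each connected component of $C_0$.

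The blocks are geometric by Proposition~\ref{prop:blocks}. Hence $\sD$ is geometric by Theorem~\ref{thm:quoted}(i).
\end{proof}

\subsection{Two examples}

\begin{example}
Let $X=[\Aff^1/\Gm]$ and $C=B\Gm$. The ideals $F^i=(x^i)$ have no invariants for $i>0$, so $X'$ is empty. For $E=\sO\oplus\sO(1)\oplus\dots\oplus\sO(n)$, the complex $\Gamma(X,E^\vee\otimes E\otimes F^m)$ vanishes exactly when $m>n$. So $m$ must depend on $E$ in the presence of infinite stabilizers.
\end{example}

\begin{example}
Let $\Gm$ act on $x$ and $y$ with weights $1$ and $-1$, and suppose that
\[
X_\cl=\bigl[\Spec\bigl(\CC[x,y]/(x^2y^2)\bigr)\big/\Gm\bigr].
\]
Take $C_0=B\Gm$. In the chart $x=e$, $y=eu$, the symmetric blow-up has equation $e^3u^2=0$, and the semistable locus is $u\ne0$. Thus $X_1=[\Spec(\CC[e]/(e^3))/\mu_2]$. Each further blow-up along $B\mu_2$ lowers the exponent by one, so $X_4=\emptyset$. For any bounded derived structure on $X$, every category $\langle E\rangle$ therefore embeds into a proper category with a full exceptional collection.
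\end{example}

\subsection{Comparison with other constructions}
Edidin and Rydh \cite{ER} blow up the whole locus $X^d$ at once, and they mention saturated symmetric blow-ups as a variant. That center is singular in general, so its perfect complexes cannot serve as components of a resolution. Lemma~\ref{lem:max}, whose proof follows the fixed point argument of \cite{Kir,ER}, allows us to remove $X^d$ through smooth centers instead.

Canonical derived Rees algebras and blow-ups were constructed by Hekking \cite{Hek}, and applied to stabilizer reduction by Hekking, Rydh and Savvas \cite{HRS}. Zhao \cite{Zha} used derived blow-ups to desingularize quasi-smooth derived schemes, and Proposition~\ref{prop:order} is a classical counterpart of that idea. Our derived structure involves choices. In return it is bounded by construction, which Proposition~\ref{prop:serre} requires.

For a classical scheme, the gluing in Proposition~\ref{prop:step} is essentially that of Kuznetsov and Lunts \cite{KL}. Their induction also relies on the gluing functor taking values in perfect complexes, as in Lemma~\ref{lem:perfect}. They require $F^m\to f_*\sO_{X'}(m)$ to be an equivalence, which fails for saturated blow-ups. Proposition~\ref{prop:serre} replaces that requirement.

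\section{Applications}\label{sec:applications}

\subsection{Orlov's question}

\begin{corollary}\label{cor:orlov}
Let $X$ satisfy $(\star)$. Every smooth and proper category $\sC$ that embeds fully faithfully into $\Perf(X)$ is geometric.
\end{corollary}

\begin{proof}
The category $\sC$ is generated by one object, so it embeds into some $\Perf(Y)$ by Theorem~\ref{thm:main}. A smooth and proper full subcategory of a proper category is admissible; see \cite[\S3]{Orl16}.
\end{proof}

For instance, the corollary applies to every smooth and proper component of a semiorthogonal decomposition of $\Perf(X)$. See \cite{SVdB21,BPT} for semiorthogonal decompositions of derived categories of Artin stacks.

Theorem~\ref{thm:main}(i) applies to quasi-smooth moduli stacks of semistable objects with proper good moduli spaces, such as those of Gieseker semistable sheaves on a smooth projective surface. Theorem~\ref{thm:main}(ii) applies to the derived moduli stacks of stable maps to a smooth projective variety.

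\subsection{Twisted sheaves}

\begin{corollary}\label{cor:twisted}
Let $Z$ be a proper scheme and let $\alpha\in H^2_{\mathrm{\acute et}}(Z,\Gm)$. The category of $\alpha$-twisted perfect complexes on $Z$ embeds fully faithfully into $\Perf(Y)$ for a smooth projective variety $Y$.
\end{corollary}

\begin{proof}
The $\Gm$-gerbe $X\to Z$ with class $\alpha$ satisfies $(\star)$. The category in question is the weight $1$ part of $\Perf(X)$, and it is generated by one object by To\"en's theorem \cite{Toe}. Now apply Theorem~\ref{thm:main}(i).
\end{proof}

If $Z$ is connected and $\alpha$ is not torsion, then there is no nonzero $\alpha$-twisted vector bundle. So this case cannot be treated with Severi--Brauer schemes.

\subsection{Stacks with a reductive group action}
The last result covers, in particular, equivariant perfect complexes on bounded proper derived schemes.

\begin{theorem}\label{thm:equivariant}
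Let a connected reductive group $G$ act on a derived stack $Z$ satisfying $(\star)$. For every $E\in\Perf([Z/G])$, the category $\langle E\rangle$ embeds fully faithfully into $\Perf(Y)$ for a smooth projective variety $Y$.
\end{theorem}

We reduce to Theorem~\ref{thm:main} by approximating $BG$. The flag variety in the next proof is a standard device for avoiding strictly semistable points.

\begin{lemma}\label{lem:approx}
Let $U$ be a finite-dimensional representation of $G$. There is a smooth quasi-projective $G$-variety $Q$ such that $[Q/G]$ is a proper Deligne--Mumford stack and $\Gamma(BG,U)\to\Gamma([Q/G],U)$ is an equivalence.
\end{lemma}

\begin{proof}
Fix a maximal torus $T$, a Borel subgroup $B\supseteq T$, and a rational Weyl-invariant inner product on the cocharacters of $T$. Choose a representation $V$ whose weights contain $0$ in the interior of their convex hull. There is then a constant $c>0$ such that every cocharacter $\gamma$ has a weight at most $-c|\gamma|$ on $V$.

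For $n\ge1$, put $P=\PP(V^{\oplus n})\times G/B$. We polarize it by $\sO(1)\boxtimes\sO(\chi)$, where $\chi$ is a rational ample weight with $|\chi|<c/2$. Suppose that $P$ has a strictly semistable point. Then some semistable point has a positive-dimensional stabilizer in $T$, whose identity component acts trivially on the fiber of the polarization. There are finitely many such stabilizers. The character of the fiber is, up to signs, the restriction of the sum of a weight of $V$ and a Weyl translate of $\chi$. So this does not happen for generic $\chi$. For such $\chi$ and $Q=P^\sst$, the stack $[Q/G]$ is proper and Deligne--Mumford.

We use Teleman's quantization theorem \cite{Tel}, in the form of \cite[Theorem~3.29]{HL}. For each Kempf--Ness stratum, with destabilizing cocharacter $\gamma$, let $\eta$ be the absolute value of the weight of $\gamma$ on the determinant of the normal bundle along the center of the stratum. Suppose that, for every stratum, the weights of $\gamma$ on $U$ have absolute value less than $\eta$. The theorem then gives $\Gamma([P/G],U)\simeq\Gamma([Q/G],U)$. The left-hand side is $\Gamma(BG,U)$, since $\Gamma(P,\sO)=\CC$.

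It remains to bound $\eta$ from below. A component of the center of a stratum lies over $\PP(V_a^{\oplus n})$, where $V_a$ is the space of $\gamma$-weight $a$. Instability gives $a>-|\chi||\gamma|$. The normal weights are the negative weights of the tangent bundle of $P$, with those of the Lie algebra of $G$ removed. The factor $\PP(V^{\oplus n})$ contributes at least $n$ negative weights of absolute value at least $a+c|\gamma|>c|\gamma|/2$. Hence $\eta\ge(nc/2-c')|\gamma|$, where $c'$ depends only on $G$. For large $n$, this exceeds the absolute values of the weights of $\gamma$ on $U$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:equivariant}]
Put $K=E^\vee\otimes E$. The pushforward of $K$ to $BG$ has underlying complex $\Gamma(Z,K)$, so its total homology is a finite-dimensional representation $U$. Choose $Q$ as in Lemma~\ref{lem:approx}, and let $X=[(Z\times Q)/G]$. By base change along $[Q/G]\to BG$, the map $\Gamma([Z/G],K)\to\Gamma(X,K)$ is an equivalence. So pullback to $X$ is fully faithful on $\langle E\rangle$.

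The stack $X$ is bounded. The group $G$ acts on the good moduli space $M$ of $Z_\cl$, and $X_\cl\to[(M\times Q)/G]$ is a good moduli space morphism. Its target is a proper Deligne--Mumford stack, whose coarse space is then a proper good moduli space for $X_\cl$. Thus $X$ satisfies $(\star)$, and Theorem~\ref{thm:main}(i) applies.
\end{proof}

\end{document}
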